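\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZZ}{\mathbb{Z}^2}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\conv}{\operatorname{conv}}

\title{A short proof of the Cyr--Kra periodicity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{37B50 (primary), 68R15, 37B10}
\keywords{Nivat's conjecture, block complexity, annihilator, periodicity}

\begin{document}

\begin{abstract}
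Cyr and Kra proved that a coloring of $\ZZ$ with at most $nk/2$ distinct
$n\times k$ blocks is periodic.  We give a short proof that uses only linear
algebra, polynomials in one variable, compactness, and the Morse--Hedlund
Theorem.  In particular, it does not use the structure theory of Kari and
Szabados.  The argument is an induction on the size of a convex window, and it
has no need of the factor $1/2$: it applies under the bound $nk$ of Nivat's
conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Block complexity and periods}
Let $\A$ be a finite alphabet.  For a sequence $\eta\in\A^{\Z}$, write
$P_\eta(n)$ for the number of different blocks of $n$ consecutive letters in
$\eta$.  A sequence with few blocks must repeat:

\begin{theorem}[Morse--Hedlund~\cite{MH}]\label{thm:MH}
If $\eta\in\A^{\Z}$ and $P_\eta(n)\leq n$ for some $n\geq1$, then $\eta$ is
periodic.
\end{theorem}

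For $\eta\in\A^{\ZZ}$ and $\vec u\in\ZZ$, let
$(T^{\vec u}\eta)(\vec x):=\eta(\vec x+\vec u)$.  A nonzero $\vec u$ with
$T^{\vec u}\eta=\eta$ is a \emph{period} of $\eta$, and $\eta$ is
\emph{periodic} if it has one.  For finite $\S\subset\ZZ$, the set of
\emph{$\S$-words} of $\eta$ and its size are denoted by
\[
\W(\S,\eta):=\{(T^{\vec u}\eta)|_{\S}\colon\vec u\in\ZZ\},\qquad
P_\eta(\S):=|\W(\S,\eta)|.
\]
In particular $P_\eta(\emptyset)=1$.  When $\S$ is an $n\times k$ rectangle we
write $P_\eta(n,k)$.

\begin{conjecture*}[Nivat~\cite{N}]
Every $\eta\in\A^{\ZZ}$ with $P_\eta(n,k)\leq nk$ for some $n,k\geq1$ is
periodic.
\end{conjecture*}

The cases $k=2$, $3$, and $4$ are treated by Sander and Tijdeman~\cite{ST}, Cyr
and Kra~\cite{CK2}, and Colle and Garibaldi~\cite{CG}, respectively.  For general
rectangles, Epifanio, Koskas, and Mignosi~\cite{EKM} obtained periodicity from
the bound $nk/144$, and Quas and Zamboni~\cite{QZ} from $nk/16$.  Our subject is
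the main theorem of~\cite{CK}:

\begin{theorem}[Cyr and Kra]\label{thm:CK}
Every $\eta\in\A^{\ZZ}$ with $P_\eta(n,k)\leq\frac{nk}{2}$ for some $n,k\geq1$ is
periodic.
\end{theorem}

Call a finite set $\S\subset\ZZ$ \emph{convex} if $\S=\conv(\S)\cap\ZZ$.  We
prove a stronger statement, because it is the one suited to induction:

\begin{theorem}\label{thm:main}
Every $\eta\in\A^{\ZZ}$ with $P_\eta(\S)\leq|\S|$ for some finite convex
$\S\subset\ZZ$ is periodic.
\end{theorem}

Taking $\S$ to be a rectangle gives Theorem~\ref{thm:CK}, and also the conjecture.
The only result on complexity that we use without proof is Theorem~\ref{thm:MH}.

\subsection{Earlier proofs and the sources of this one}
The proof in~\cite{CK} studies nonexpansive directions.  It constructs a coloring
that is doubly periodic on a large region, bounds the periods there, and counts
words along the boundary of the region.  Szabados~\cite{Sz} found a much shorter
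proof.  He first settles the conjecture for sums of two periodic colorings and
then reduces Theorem~\ref{thm:CK} to that case.  Both steps rely on the theory of
Kari and Szabados~\cite{KS}, which uses the Nullstellensatz to annihilate $\eta$
by a product of operators $T^{\vec u}-1$, and goes on to decompose $\eta$ into
periodic summands and to describe its ideal of annihilators.

We keep Szabados's argument for two periods and dispense with that theory.  What
makes this possible is Lemma~\ref{lem:rows}: if a polynomial annihilates a
finitely valued function that vanishes on a lower half plane, then so does each
row of the polynomial.  This lemma takes a few lines to prove and serves twice.
It spreads periodicity from a strip to the plane, and it supplies the dimension
count by which we shrink the window.  A second saving comes from inducting over
all convex windows.  The window of a minimal counterexample already has the
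properties of the generating and balanced sets of~\cite{CK}, so no such sets need
to be constructed.

These two simplifications are what this paper offers; the other ideas come from
elsewhere.  Annihilators and Lemma~\ref{lem:ann} are from~\cite{KS}.  The
statement of Corollary~\ref{cor:strip} is in~\cite{Sz}, where it is deduced
from~\cite{KS}.  Lemma~\ref{lem:pair} is a standard form of a theorem of Boyle and
Lind~\cite{BL}, and Kari and Moutot~\cite{KM} have applied annihilators to
differences of colorings that agree on a half plane.  The counting in
Section~\ref{sec:determine} is due to Cyr and Kra~\cite{CK}, and the pigeonhole
argument in Section~\ref{sec:finish} is due to Szabados~\cite{Sz}.

The idea of Proposition~\ref{prop:descent}, which is to apply the generator of the
annihilators of such a difference and then induct on the window, is not mine
either.  I recall it from an AI-assisted manuscript~\cite{H}, circulated in 2026,
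that announced a proof of Nivat's conjecture.  As I remember it, that argument
starts from the product theorem of~\cite{KS}, inducts on rectangles, and handles
two periods by a separate theorem.  I also recall a separate announcement of the
convex case.  I have not been able to consult either text, so these attributions
are from memory, and I claim no priority for the statement of
Theorem~\ref{thm:main}.  Nothing below depends on either announcement.

\subsection{Outline of the paper}
Section~\ref{sec:ann} contains the algebra.  In Section~\ref{sec:descent} we show
that a suitable linear combination of translates of $\eta$ satisfies the
complexity bound on a smaller window.  In Section~\ref{sec:proof} we apply this to
a minimal counterexample and prove Theorem~\ref{thm:main}.

\section{Annihilators and periodicity}\label{sec:ann}

\subsection{Notation and terminology}
After renaming the letters, we may take $\A\subset\Q$.  From now on, a
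\emph{coloring} is any function $\ZZ\to\Q$ with finitely many values.  Let
$X_\eta$ be the closure of the set of translates of $\eta$ in the compact space
$\A^{\ZZ}$.  Every $\S$-word of an element of $X_\eta$ is an $\S$-word of $\eta$.
For $M\in GL_2(\Z)$, the \emph{change of coordinates}
$(\eta,\S)\mapsto(\eta\circ M,M^{-1}\S)$ preserves periodicity, convexity, $|\S|$,
and $P_\eta(\S)$.

Put $s:=T^{(1,0)}$ and $t:=T^{(0,1)}$.  A Laurent polynomial
$f=\sum c_{\vec u}T^{\vec u}\in\Q[s^{\pm1},t^{\pm1}]$ sends a coloring $\xi$ to
the coloring
\[
(f\xi)(\vec x)=\sum_{\vec u}c_{\vec u}\,\xi(\vec x+\vec u),
\]
and it \emph{annihilates} $\xi$ if $f\xi=0$.  Its \emph{support} is
$\{\vec u\colon c_{\vec u}\neq0\}$.  We identify the polynomials supported in $\S$
with vectors in $\Q^{\S}$.  For such $f$, the number $(f\xi)(\vec x)$ is the dot
product of $f$ with $(T^{\vec x}\xi)|_\S$, and so
\begin{equation}\label{eq:perp}
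f\xi=0\quad\Longleftrightarrow\quad f\perp\W(\S,\xi).
\end{equation}

\emph{Row $y$} of $\xi$ is the sequence $\xi_y:=\xi(\cdot,y)$; the ring
$\Q[s^{\pm1}]$ acts on each row separately.  We call $\xi$ \emph{horizontally
periodic} if $(s^q-1)\xi=0$ for some $q\geq1$.

\begin{lemma}\label{lem:ann}
If $P_\eta(\S)\leq|\S|$, then there is a nonzero $f$ supported in $\S$ that
annihilates $\alpha-\beta$ for all $\alpha,\beta\in X_\eta$.
\end{lemma}

\begin{proof}
The differences of elements of $\W(\S,\eta)$ span a subspace of $\Q^\S$ of
dimension at most $P_\eta(\S)-1<|\S|$.  Take $f\neq0$ orthogonal to it and
apply~\eqref{eq:perp}.
\end{proof}

\subsection{One variable: linear recurrences}

\begin{lemma}\label{lem:rec}
Let $\xi$ be a coloring and let $g\in\Q[s^{\pm1}]$ be nonzero.  If each row of
$\xi$ is annihilated by some power of $g$, then $g\xi=0$ and $\xi$ is horizontally
periodic.
\end{lemma}

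\begin{proof}
Multiplying by a power of $s$, we may assume that $g\in\Q[s]$ and $g(0)\neq0$.
Let $a$ be the number of values of $\xi$.  If a row is annihilated by a polynomial
of degree $m$ with nonzero constant term, then any $m$ consecutive entries
determine both the next entry and the previous one.  By the Pigeonhole Principle,
the row then has a period of at most $a^m$.

Hence a row $\xi_y$ that is annihilated by $g^N$ is also annihilated by some
$s^q-1$, and so by $\gcd(g^N,s^q-1)$.  Since $s^q-1$ has no repeated factor in
$\Q[s]$, this greatest common divisor divides $g$.  Thus $g\xi_y=0$ for every $y$.
By the first paragraph, every row now has a period of at most $a^{\deg g}$, and so
the rows have a common period.
\end{proof}

\subsection{Half planes and strips}

\begin{lemma}\label{lem:rows}
Let $\xi$ be a coloring with $\xi_y=0$ for all $y<0$, and suppose that a nonzero
$f=\sum_jf_j(s)t^j$ annihilates $\xi$.  Then every $f_j$ annihilates $\xi$, and
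$\xi$ is horizontally periodic.
\end{lemma}

\begin{proof}
Multiplying by a power of $t$, we may assume that $f_0\neq0$ and that $f_j=0$ for
$j>0$.  Row $y$ of the equation $f\xi=0$ reads
\[
f_0\,\xi_y=-\sum_{j<0}f_j\,\xi_{y+j}.
\]
Induction on $y$ gives $f_0^{\,y+1}\xi_y=0$ for all $y\geq0$.  By
Lemma~\ref{lem:rec}, $f_0\xi=0$ and $\xi$ is horizontally periodic.  Now $f-f_0$
annihilates $\xi$ and has fewer terms than $f$, so we may repeat the argument
until no terms remain.
\end{proof}

\begin{corollary}\label{cor:strip}
Suppose that $P_\eta(\S)\leq|\S|$, where $\S\subset\Z\times[-h,0]$ for an integer
$h\geq0$.  If the rows $\eta_y$ with $-h\leq y<0$ are periodic, then $\eta$ is
horizontally periodic.
\end{corollary}

\begin{proof}
Choose $q\geq1$ such that $\xi:=(s^q-1)\eta$ vanishes on these rows.  Then
$\xi=\xi^++\xi^-$, where $\xi^+$ vanishes outside $\{y\geq0\}$ and $\xi^-$
vanishes outside $\{y<-h\}$.  No translate of $\S$ meets both of these half
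planes, so every $\S$-word of $\xi^+$ or $\xi^-$ is either zero or an $\S$-word of
$\xi$.  The polynomial $f$ of Lemma~\ref{lem:ann} annihilates $\xi$, and so
by~\eqref{eq:perp} it annihilates $\xi^+$ and $\xi^-$.  Both are horizontally
periodic by Lemma~\ref{lem:rows}, which applies to $\xi^-$ after the reflection
$y\mapsto-h-1-y$.  Therefore $(s^p-1)(s^q-1)\eta=0$ for some $p\geq1$, and
Lemma~\ref{lem:rec} finishes the proof.
\end{proof}

\section{Passing to a smaller window}\label{sec:descent}

\subsection{Two colorings that agree on a half plane}

\begin{lemma}\label{lem:pair}
Suppose that $\eta$ is not periodic and $P_\eta(\S)\leq|\S|$.  After a change of
coordinates, there are distinct $\alpha,\beta\in X_\eta$ with $\alpha_y=\beta_y$
for all $y<0$.
\end{lemma}

\begin{proof}
Since $\eta$ has infinitely many translates, for each $n\geq1$ two distinct
translates agree on the disk of radius $n$ about the origin.  Let $\vec z_n$ be a
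point of least Euclidean norm at which they differ, so that $\|\vec z_n\|\geq n$.
Applying $T^{\vec z_n}$ gives translates $\alpha_n,\beta_n$ that differ at
$\vec0$ and agree at every $\vec x$ with $\|\vec x+\vec z_n\|<\|\vec z_n\|$, that
is, with $\|\vec x\|^2+2\,\vec x\cdot\vec z_n<0$.  Along a subsequence,
$\alpha_n\to\alpha$, $\beta_n\to\beta$, and $\vec z_n/\|\vec z_n\|$ tends to a
unit vector $\vec\nu$.  Then $\xi:=\alpha-\beta$ satisfies $\xi(\vec0)\neq0$, and
$\xi(\vec x)=0$ whenever $\vec x\cdot\vec\nu<0$.

Let $f=\sum c_{\vec u}T^{\vec u}$ be given by Lemma~\ref{lem:ann}, and let
$\vec u$ maximize $\vec u\cdot\vec\nu$ over the support of $f$.  If there were no
other maximizer, then $0=(f\xi)(-\vec u)=c_{\vec u}\,\xi(\vec0)\neq0$.  So there
are two, and their difference is a nonzero integer vector orthogonal to $\vec\nu$.
Hence $\ZZ$ has a basis $\vec e_1,\vec e_2$ with
$\vec e_1\cdot\vec\nu=0<\vec e_2\cdot\vec\nu$, and this basis gives the required
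coordinates.
\end{proof}

\subsection{Counting dimensions}

\begin{proposition}\label{prop:descent}
Suppose that $\S$ is convex, that $P_\eta(\S)\leq|\S|$, and that distinct
$\alpha,\beta\in X_\eta$ satisfy $\alpha_y=\beta_y$ for all $y<0$.  Then there
are a nonzero $g\in\Q[s]$ and a convex $\S'\subsetneq\S$ such that
$P_{g\eta}(\S')\leq|\S'|$.
\end{proposition}

\begin{proof}
Let $\xi:=\alpha-\beta\neq0$.  By Lemmas~\ref{lem:ann} and~\ref{lem:rows}, the
annihilators of $\xi$ in $\Q[s^{\pm1}]$ form a nonzero proper ideal.  Choose a
generator
\[
g=g_0+g_1s+\dots+g_ms^m,\qquad g_0g_m\neq0,\quad m\geq1.
\]
By Lemma~\ref{lem:rows}, the annihilators of $\xi$ in $\Q[s^{\pm1},t^{\pm1}]$ are
exactly the multiples of $g$.

Let $\S':=\S\cap(\S-(m,0))$, a proper convex subset of $\S$.  Each row of $\S$ is
an interval, and $\S'$ is obtained by deleting the last $m$ points of each row
(or the whole row, if it is shorter).  If a row of the support of a Laurent
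polynomial $\phi$ has endpoints $a\leq b$, then the same row of the support of
$g\phi$ has endpoints $a$ and $b+m$.  Thus $g\phi$ is supported in $\S$ if and
only if $\phi$ is supported in $\S'$.  The annihilators of $\xi$ supported in $\S$
therefore form a space of dimension $|\S'|$, and~\eqref{eq:perp} gives
\begin{equation}\label{eq:dim}
\dim\operatorname{span}\W(\S,\xi)=|\S|-|\S'|.
\end{equation}

For any coloring $\gamma$, the word $\gamma|_\S$ determines $(g\gamma)|_{\S'}$.
This defines a surjection $\W(\S,\eta)\to\W(\S',g\eta)$.  Let $V\subseteq\Q^\S$ be
spanned by the differences of pairs of words lying in a common fiber of this map.
A fiber with $r$ elements contributes at most $r-1$ to the dimension, and so
\[
\dim V\leq P_\eta(\S)-P_{g\eta}(\S').
\]
Since $g\alpha=g\beta$, the words $(T^{\vec u}\alpha)|_\S$ and
$(T^{\vec u}\beta)|_\S$ lie in a common fiber for every $\vec u$.  Hence
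$\W(\S,\xi)\subseteq V$, and by~\eqref{eq:dim},
\[
P_{g\eta}(\S')\leq P_\eta(\S)-\bigl(|\S|-|\S'|\bigr)\leq|\S'|.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{A minimal counterexample}
Suppose the theorem fails.  Among all pairs consisting of a nonperiodic coloring
$\eta$ and a finite convex set $\S$ with $P_\eta(\S)\leq|\S|$, choose one with
$|\S|$ least.  The alphabet is allowed to vary in this choice.  Then
$\S\neq\emptyset$, and
\begin{equation}\label{eq:min}
P_\eta(\T)\geq|\T|+1\quad\text{for every convex }\T\subsetneq\S.
\end{equation}

Change coordinates as in Lemma~\ref{lem:pair} and apply
Proposition~\ref{prop:descent}.  By minimality, the coloring $g\eta$ has a period
$\vec v=(v_1,v_2)$, and so $g\,(T^{\vec v}-1)\eta=0$.  If $v_2=0$, then
$g\,(T^{\vec v}-1)$ is a nonzero element of $\Q[s^{\pm1}]$, and
Lemma~\ref{lem:rec} makes $\eta$ periodic.  So $v_2\neq0$.  Applying
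Lemma~\ref{lem:rec} to $(T^{\vec v}-1)\eta$, we obtain $q\geq1$ with
\begin{equation}\label{eq:two}
(s^q-1)(T^{\vec v}-1)\eta=0.
\end{equation}

We have no further use for the two colorings of Lemma~\ref{lem:pair}.  Reflecting
$\eta$, $\S$, and $\vec v$ in the horizontal axis preserves~\eqref{eq:min}
and~\eqref{eq:two}, so we may assume that the top row $E$ of $\S$ has no more
points than the bottom row.  Replacing $\vec v$ by $-\vec v$ if necessary, we may
also assume that $v_2>0$.  Translate $\S$ so that its top row is at height $0$,
let $-h\leq0$ be the height of its bottom row, and put
\[
B:=\{(x,y)\in\ZZ\colon -h\leq y<0\}.
\]

\subsection{A strip determines the half plane above it}\label{sec:determine}

\begin{claim}\label{claim}
Two translates of $\eta$ that agree on $B$ also agree on $\{y\geq0\}$.
\end{claim}

\begin{proof}
Call the translates $\alpha$ and $\beta$.  It suffices to show that
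$\alpha_0=\beta_0$, since we can then pass to $t\alpha$ and $t\beta$ and continue
upward.  Suppose instead that $\alpha_0\neq\beta_0$.

An endpoint $\vec z$ of $E$ is an extreme point of $\conv(\S)$, so
$\S\setminus\{\vec z\}$ is convex.  By~\eqref{eq:min},
$P_\eta(\S\setminus\{\vec z\})\geq|\S|\geq P_\eta(\S)$.  Thus an $\S$-word of
$\eta$ is determined by its restriction to $\S\setminus\{\vec z\}$.  If $\alpha$
and $\beta$ agreed on some $\S+(i,0)$, then on each of the sets $\S+(i\pm1,0)$
they would agree except possibly at one endpoint of the top row, and hence at that
point too.  Induction in both directions would then give $\alpha_0=\beta_0$.  So
they differ on $\S+(i,0)$ for every $i\in\Z$.

Since $\S\setminus E\subseteq B$, it follows that each word
$(s^i\alpha)|_{\S\setminus E}$ has at least two extensions in $\W(\S,\eta)$.
By~\eqref{eq:min}, the number of $(\S\setminus E)$-words with this property is at
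most
\[
P_\eta(\S)-P_\eta(\S\setminus E)\leq|E|-1=:\ell.
\]
Hence $\ell\geq1$, and there are at most $\ell$ distinct words
$(s^i\alpha)|_{\S\setminus E}$ with $i\in\Z$.

The top and bottom rows of $\S$ both span segments of length at least $\ell$.  By
convexity, the horizontal section of $\conv(\S)$ at each integer height
$y\in[-h,0)$ has length at least $\ell$, and so it contains $\ell$ consecutive
points of $\S\setminus E$.  Each row $\alpha_y$ with $-h\leq y<0$ therefore has at
most $\ell$ blocks of length $\ell$, and is periodic by Theorem~\ref{thm:MH}.  By
Corollary~\ref{cor:strip}, $\alpha$ is periodic.  This is impossible, because
$\alpha$ is a translate of $\eta$.
\end{proof}

\subsection{Completing the proof}\label{sec:finish}
For every $j\in\Z$, the Laurent polynomial $T^{j\vec v}-1$ is a multiple of
$T^{\vec v}-1$.  By~\eqref{eq:two}, the colorings $T^{j\vec v}\eta-\eta$ all have
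period $(q,0)$.  Their values lie in one finite set, so they have only finitely
many restrictions to $B$.  The translates $T^{j\vec v}\eta$ therefore also have
only finitely many restrictions to $B$, say $N$.

Fix $J\in\Z$.  There are integers $J-N\leq i<j\leq J$ such that $T^{i\vec v}\eta$
and $T^{j\vec v}\eta$ agree on $B$, and hence on $\{y\geq0\}$ by
Claim~\ref{claim}.  Since $iv_2\leq Jv_2$, this gives
\[
\eta\bigl(\vec x+(j-i)\vec v\bigr)=\eta(\vec x)\qquad
\text{for all }\vec x\in\{y\geq Jv_2\}.
\]
Adding $\vec v$ maps this half plane into itself, and $j-i$ divides $N!$.  Thus
$\eta(\vec x+N!\,\vec v)=\eta(\vec x)$ on the same half plane.  Letting
$J\to-\infty$ shows that $N!\,\vec v$ is a period of $\eta$, a contradiction.
This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:CK}.\qed

\begin{remark}
The two theorems on nonexpansive lines from which Cyr and Kra derive
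Theorem~\ref{thm:CK} also follow.  A period $\vec u$ of $\eta$ is a period of
every element of $X_\eta$.  If a line through the origin does not contain
$\vec u$, then elements of $X_\eta$ are determined by their restrictions to a
sufficiently wide strip around it; that is, the line is expansive.  So when
$P_\eta(n,k)\leq nk$, there is at most one nonexpansive line, and if there is one,
it is rational and contains every period of $\eta$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} M.~Boyle and D.~Lind, \emph{Expansive subdynamics},
Trans. Amer. Math. Soc. \textbf{349} (1997), 55--102.

\bibitem{CG} C.~F.~Colle and E.~Garibaldi, \emph{A modular structure theorem for
minimal periodic decompositions and periodicity of configurations with
$P_\eta(4,n)\leq4n$}, arXiv:2606.10193.

\bibitem{CK} V.~Cyr and B.~Kra, \emph{Nonexpansive $\ZZ$-subdynamics and Nivat's
conjecture}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6487--6537.

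\bibitem{CK2} V.~Cyr and B.~Kra, \emph{Complexity of short rectangles and
periodicity}, European J. Combin. \textbf{52} (2016), 146--173.

\bibitem{EKM} C.~Epifanio, M.~Koskas, and F.~Mignosi, \emph{On a conjecture on
bidimensional words}, Theoret. Comput. Sci. \textbf{299} (2003), 123--150.

\bibitem{KM} J.~Kari and E.~Moutot, \emph{Decidability and periodicity of low
complexity tilings}, STACS 2020, LIPIcs \textbf{154}, Article 14.

\bibitem{KS} J.~Kari and M.~Szabados, \emph{An algebraic geometric approach to
Nivat's conjecture}, Inform. and Comput. \textbf{271} (2020), 104481.

\bibitem{MH} M.~Morse and G.~A.~Hedlund, \emph{Symbolic dynamics},
Amer. J. Math. \textbf{60} (1938), 815--866.

\bibitem{N} M.~Nivat, invited talk at ICALP, Bologna, 1997.

\bibitem{QZ} A.~Quas and L.~Zamboni, \emph{Periodicity and local complexity},
Theoret. Comput. Sci. \textbf{319} (2004), 229--240.

\bibitem{ST} J.~W.~Sander and R.~Tijdeman, \emph{The rectangle complexity of
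functions on two-dimensional lattices}, Theoret. Comput. Sci. \textbf{270} (2002),
857--863.

\bibitem{Sz} M.~Szabados, \emph{Nivat's conjecture holds for sums of two periodic
configurations}, SOFSEM 2018; arXiv:1710.05360.

\bibitem{H} Unrefereed AI-assisted manuscript on Nivat's conjecture, 2026,
recalled as the GitHub repository \texttt{boonsuan/nivat}.  Cited from memory, for
attribution only; details unverified.

\end{thebibliography}

\end{document}
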